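\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks]{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\hE}{\widehat{\mathbb E}}
\newcommand{\hP}{\widehat{\mathbb P}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\bK}{\mathbf K}
\newcommand{\Kl}{K_{\mathrm{lin}}}
\newcommand{\lc}{\lambda_{\mathrm c}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\lse}{lse}
\DeclareMathOperator{\corr}{cor}
\DeclareMathOperator{\diag}{diag}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

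\begin{document}
\title{The Parisi formula at extensive rank and the multi-spiked tensor model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Spherical spin glasses, Stiefel manifold, Parisi formula, Multi-spiked tensor model, Rectangular spherical integrals}

\begin{abstract}
We consider the sum of a spherical mixed $p$-spin Hamiltonian over an orthonormal frame of $r$ vectors in $\R^N$, where $r/N\to\alpha\in(0,1]$. This is the noise in the likelihood landscape of the multi-spiked tensor model, and a vector spin glass whose spin dimension is proportional to $N$. We prove that its maximum and its free energy at every temperature converge. The limits are given by a Parisi formula built from full-rank rectangular spherical integrals. The main step is a synchronization estimate for overlap matrices of growing size. As an application, we find the sharp threshold for weak recovery of $\alpha N$ orthonormal spikes from a noisy tensor. It is an explicit one-dimensional minimum and lies strictly below the rank-one threshold.
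\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper determines how large a Gaussian polynomial can be made, on average over an orthonormal frame of $\R^N$, when the size $r$ of the frame is proportional to $N$. For $r=1$ the question is that of the ground state of a spherical spin glass. When $r$ is of order $N$, the orthogonality constraints remove a positive fraction of the degrees of freedom. The vectors then interact at leading order, and two configurations are compared through an overlap matrix with order $N^2$ entries. We solve this model at all temperatures. The results concern the typical landscape, not annealed averages.

\subsection{Model and main results}

Throughout, $r=r(N)\le N$ and $r/N\to\alpha\in(0,1]$. The configuration space is the Stiefel manifold
\[
\St=\{X=(x_1,\dots,x_r)\in\R^{N\times r}\colon X^\top X=I_r\},
\]
with its $O(N)$-invariant probability measure $\mathrm dX$. For $r=N$ it is the orthogonal group. Fix a nonzero polynomial $\xi(q)=\sum_{p\ge3}c_p^2q^p$ and independent tensors $W^{(p)}\in(\R^N)^{\otimes p}$ with i.i.d.\ standard Gaussian entries. Set
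\[
H_N(x)=\sqrt N\sum_pc_p\ip{W^{(p)}}{x^{\otimes p}},\qquad \cH(X)=\sum_{i=1}^rH_N(x_i).
\]
All columns see the same disorder, so the covariance of $\cH$ is
\begin{equation}\label{eq:cov}
K_\xi(X,X')=N\sum_{i,j=1}^r\xi(Q_{ij}),\qquad Q=X^\top X'.
\end{equation}
The free energy at inverse temperature $\beta\in(0,\infty)$ and the ground state energy are
\[
F_N(\beta)=\frac1{\beta Nr}\log\int_{\St}e^{\beta\cH(X)}\dd X,\qquad F_N(\infty)=\frac1{Nr}\max_{\St}\cH .
\]
Our main result, Theorem~\ref{thm:main}, states that for every $\beta\in(0,\infty]$,
\[
\lim_{N\to\infty}F_N(\beta)=\inf_\gamma\cP_\beta(\gamma)\quad\text{almost surely}.
\]
The order parameter $\gamma$ is a single nondecreasing function, as in the classical Parisi formula. The Parisi equation, however, is replaced by a variational problem for a sequence of singular value distributions. No parity assumption is made on $\xi$.

\subsection{Motivation}

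Fix $p\ge3$ and put $\tau(X)=\sum_ix_i^{\otimes p}$. In the multi-spiked tensor model one observes
\begin{equation}\label{eq:model}
Y=\lambda\sqrt N\,\tau(U)+W^{(p)},
\end{equation}
where the unknown frame $U=(u_1,\dots,u_r)$ is uniform on $\St$ and independent of the noise. The maximum likelihood estimator maximizes
\begin{equation}\label{eq:lik}
\cL(X)=\sqrt N\ip{Y}{\tau(X)}=\lambda N\sum_{i,j}\ip{u_i}{x_j}^p+\cH(X),\qquad \xi(q)=q^p .
\end{equation}
Up to normalization, this is the Stiefel landscape of Piccolo~\cite[Section 1.2]{Pic} with equal signal strengths. That paper computes the annealed complexity of a simpler function on the sphere, with a fixed number of spikes, and leaves the Stiefel landscape as a problem for future work.

We address the height of this landscape and its statistical consequences when the number of spikes is extensive. Theorem~\ref{thm:threshold} gives the exact signal strength $\lc$ at which recovery of the spikes becomes possible, and the limit of $\max\cL/(Nr)$ for all $\lambda\le\lc$. We do not count critical points, and we only bracket the threshold of the maximum likelihood estimator itself.

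\subsection{Related work}

The Parisi formula is due to Guerra~\cite{Gue} and Talagrand~\cite{Tal}; see~\cite{Pan} for general mixtures and~\cite{TalS,WKC13} for the sphere. Its zero-temperature versions are in~\cite{AC17,CS}. A fixed number of spherical systems with constrained overlaps was studied by Panchenko and Talagrand~\cite{PT}, Ko~\cite{Ko} and H.-B.~Chen~\cite{HBC}, the last two after Panchenko's solution of vector spin models~\cite{PanV}. Husson and Ko~\cite{HK} allowed the spin dimension to grow sublinearly when the Hamiltonian is quadratic. We know of no earlier Parisi formula in which the spin dimension is proportional to $N$.

The spiked tensor model goes back to Richard and Montanari~\cite{RM}. At rank one, its landscape was studied in~\cite{BMMN} and its statistical threshold was found in~\cite{LML,JLM}. The identification of that threshold with a spin glass critical temperature, which we follow, comes from~\cite{WKC19,JLM}. Gradient dynamics on the Stiefel manifold with a fixed number of spikes were analyzed in~\cite{BGP}.

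We rely on recent progress on non-convex spin glasses. Chen, Ho and Issa~\cite[Proposition 5.5]{CHI} proved that the pressure of a finite transitive Gaussian system is concave in its covariance. We claim no novelty for this principle, but we include a full proof of the version needed here, since $\St$ is not finite. For spins of fixed dimension, log-concavity gives concentration of the overlap at each level of a hierarchy~\cite{BM,CHI,CCM}; these papers build on an observation of Aronow and Lopatto. The derivation of a variational formula from two tangent inequalities appears, for inference models, in~\cite[Appendix B]{CCM}.

\subsection{Outline of proofs}

We compare $\cH$ with a hierarchy of linear Gaussian fields. Concavity gives a tangent inequality at each of the two models. These give the upper and the lower bound, provided that at most levels $\ell$ of the hierarchy the overlap matrix $Q$ may be replaced in~\eqref{eq:cov} by a deterministic multiple $q_\ell I_r$ of the identity.

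This replacement is the main difficulty. It fails in the Frobenius norm: for two independent uniform frames, $\E Q=0$ while $\E\|Q\|^2\sim\alpha r$. One must also exclude that the columns split into groups with different overlaps, or that two replicas share columns in a different order. We prove that the replacement is valid in the entrywise $\ell^4$ norm. The key observation is that the entrywise cube of a matrix of bounded operator norm is a bounded multiple of a convex combination of signed permutation matrices. There are only $e^{o(Nr)}$ of these, and concavity gives concentration at speed $Nr$ in each of their directions. Matrix-valued identities of Ghirlanda--Guerra type~\cite{GG} can therefore be tested against the cube of the centered overlap, and two such identities yield the estimate.

The linear model depends only on singular values. We evaluate it with the large deviation principle for Wishart matrices and the asymptotics of rectangular spherical integrals of Guionnet and Huang~\cite{GH}.

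\subsection{Overview}

Section~\ref{sec:main} contains the statements and Section~\ref{sec:back} the tools. The Parisi formula is proved in Section~\ref{sec:proof}. Section~\ref{sec:analysis} analyzes the formula and derives the recovery threshold. Concavity is proved in Appendix~\ref{app}.

\section{Main results}\label{sec:main}

We write $\ip{\cdot}{\cdot}$ and $\|\cdot\|$ for the Frobenius inner product and norm. The letter $Z$ always denotes an $N\times r$ matrix with i.i.d.\ standard Gaussian entries. For $B\in\R^{N\times r}$, let $\mu_B$ be the empirical distribution of its $r$ singular values. Let $\cM$ be the set of compactly supported probability measures on $[0,\infty)$. We write $m_j(\mu)$ for the $j$th moment of $\mu$, and $c\cdot\mu$ for its image under $x\mapsto cx$. Finally, $\theta(q)=q\xi'(q)-\xi(q)$.

\subsection{Free energy and ground state}

\begin{defn}
The \emph{Wishart rate function} is
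\[
I(\mu)=\frac{m_2(\mu)}2-\frac\alpha2\iint\log|x^2-y^2|\,\mu(\mathrm dx)\mu(\mathrm dy)-(1-\alpha)\int\log x\,\mu(\mathrm dx)-C_\alpha,
\]
where $C_\alpha$ is such that $\min I=0$, and the last integral is omitted if $\alpha=1$. The \emph{rectangular spherical integral} is
\[
J_N(A,B)=\frac1{Nr}\log\int_{O(N)}\int_{O(r)}e^{N\ip{A}{OBO'}}\dd O'\dd O .
\]
For $\mu,\nu\in\cM$, let $J(\mu,\nu)$ be its limit along matrices of bounded operator norm with $\mu_A\to\mu$ and $\mu_B\to\nu$ (Lemma~\ref{lem:GH}). For $a>0$, set
\[
D_a(\mu,\nu)=I(a^{-1/2}\cdot\nu)+\frac{m_2(\mu)}{2a}-J(a^{-1}\cdot\mu,\nu).
\]
\end{defn}

Thus $D_a(\mu,\nu)$ is the large deviation cost of moving the singular values from $\mu$ to $\nu$ by adding $\sqrt{a/N}\,Z$. A hydrodynamic formula for $J$ is given in~\cite[Theorem 1.1]{GH}.

\begin{defn}
Let $\Gamma_\beta$ be the set of nondecreasing right-continuous step functions $\gamma\colon[0,1)\to[0,\infty)$ with finitely many steps and $\gamma\le\beta$. Let $\Gamma_\beta^+$ consist of those that are positive. Suppose that $\gamma\in\Gamma^+_\beta$ equals $\gamma_\ell$ on $[s_{\ell-1},s_\ell)$, where $0=s_0<\dots<s_n=1$, and put $a_\ell=\xi'(s_\ell)-\xi'(s_{\ell-1})$. The \emph{Parisi functional} is
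\[
\cP_\beta(\gamma)=\sup_{\mu_1,\dots,\mu_n\in\cM}\Big\{g_\beta(\mu_n)-\sum_{\ell=1}^n\frac{D_{a_\ell}(\mu_{\ell-1},\mu_\ell)}{\gamma_\ell}\Big\}-\frac12\int_0^1\gamma(q)\theta'(q)\dd q,
\]
where $\mu_0=\delta_0$, $g_\beta(\mu)=\beta^{-1}J(\mu,\delta_\beta)$ for $\beta<\infty$, and $g_\infty(\mu)=m_1(\mu)$.
\end{defn}

\begin{thm}\label{thm:main}
For every $\alpha\in(0,1]$ and $\beta\in(0,\infty]$, almost surely and in $L^1$,
\[
\lim_{N\to\infty}F_N(\beta)=\inf_{\gamma\in\Gamma^+_\beta}\cP_\beta(\gamma).
\]
\end{thm}

For $\xi(q)=q^p$, we denote the limiting ground state energy by $E_p(\alpha)$.

\subsection{Recovery of extensively many spikes}

We measure the quality of an estimator $X\in\St$ by
\[
\corr(X)=\frac1r\ip{\tau(U)}{\tau(X)}=\frac1r\sum_{i,j}\ip{u_i}{x_j}^p,
\]
which does not depend on the order of the columns.

\begin{defn}
For $s\ge0$, let $\rho_s\in\cM$ be the limiting singular value distribution of $\sqrt s\,U+Z/\sqrt N$. By~\cite{DS}, the transform $g(z)=\int(x^2-z)^{-1}\rho_s(\mathrm dx)$ solves
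\begin{equation}\label{eq:DS}
\frac1g=\frac s{1+\alpha g}-(1+\alpha g)z+1-\alpha .
\end{equation}
Put $\psi(s)=I(\rho_s)$, and define $\lc=\lc(p,\alpha)$ by
\begin{equation}\label{eq:lc}
\lc^2=\frac{(p-1)^{p-1}}{p^p}\,\inf_{s>0}\frac{s^p}{(2\psi(s))^{p-1}} .
\end{equation}
\end{defn}

\begin{thm}\label{thm:threshold}
Let $p\ge3$ and $\xi(q)=q^p$. Then $\lc\in(0,\infty)$, and for finite $\beta$ we have $\lim F_N(\beta)=\beta/2$ if and only if $\beta\le\lc$. In the model~\eqref{eq:model}, the following statements hold.
\begin{enumerate}
\item If $\lambda<\lc$, then $\E\corr(X)\to0$ for every sequence of estimators.
\item If $\lambda>\lc$, then $\liminf\E\corr(X)>0$ when $X$ is sampled from the posterior distribution.
\item If $\lambda\le\lc$, then $\max\cL/(Nr)\to E_p(\alpha)$ in probability. If $\lambda>E_p(\alpha)$, then the maximizer of $\cL$ satisfies $\corr(X)\ge1-E_p(\alpha)/\lambda-o(1)$ with probability tending to one.
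\end{enumerate}
\end{thm}

In particular, the threshold of the maximum likelihood estimator lies in $[\lc,E_p(\alpha)]$.

\subsection{Analyzing the variational formulas}

We compare these constants with their rank-one counterparts. By~\cite{JLM} and~\cite{CS}, the latter are
\[
\lc(p,0)=\sup\{\lambda\colon\lambda^2t^p+t+\log(1-t)\le0\text{ on }[0,1)\},\qquad E_p(0)=\frac{p+z}{\sqrt{p(1+z)}},
\]
where $z>0$ solves $z^{-2}(1+z)\log(1+z)-z^{-1}=p^{-1}$.

\begin{prop}\label{prop:strict}
For all $p\ge3$ and $\alpha\in(0,1]$, we have $\lc(p,\alpha)<\lc(p,0)$ and $E_p(\alpha)<E_p(0)$.
\end{prop}

So the rank-one answers fail at every positive $\alpha$. There is a range of signal strengths in which a single spike cannot be recovered but $\alpha N$ orthonormal spikes can. Moreover, the pure $p$-spin model has no orthonormal family of $\alpha N$ near-ground states.

\section{Background}\label{sec:back}

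\subsection{Singular values and spherical integrals}

Let $\cM_1$ be the space of probability measures on $[0,\infty)$ with finite mean, equipped with the Wasserstein distance $W_1$.

\begin{lem}[{\cite[Section 5.5]{HP}}]\label{lem:HP}
The measures $\mu_{Z/\sqrt N}$ satisfy a large deviation principle in $\cM_1$ with speed $Nr$ and good rate function $I$. The only zero of $I$ is $\rho_0$.
\end{lem}

The reference uses the weak topology. The result holds for $W_1$ because $\E e^{\|Z\|^2/4}=2^{Nr/2}$ and the sets $\{m_2\le L\}$ are compact in $\cM_1$.

\begin{lem}[{\cite[Theorem 1.1]{GH}}]\label{lem:GH}
Let $A_N,B_N$ have bounded operator norms, with $\mu_{A_N}\to\mu$ and $\mu_{B_N}\to\nu$. Then $J_N(A_N,B_N)$ converges to a limit that depends only on $\alpha$, $\mu$ and $\nu$.
\end{lem}

In~\cite{GH} the limit measures are assumed to have finite logarithmic energies and logarithmic moments. This assumption is removed by approximation, since $J_N$ is symmetric in its two arguments and
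\begin{equation}\label{eq:JLip}
|J_N(A,B)-J_N(A,B')|\le\|A\|_{\mathrm{op}}\,W_1(\mu_B,\mu_{B'}).
\end{equation}

\subsection{Concavity of the hierarchical pressure}\label{sub:hier}

A kernel on $\St$ is \emph{admissible} if it has the form $K(X,X')=\ip{\varphi(X)}{\varphi(X')}$, for a polynomial map $\varphi$ into a Euclidean space, and if $K(OX,OX')=K(X,X')$ for all $O\in O(N)$. In that case $K(X,X)$ is constant. Two examples are $K_\xi$ and $\Kl(X,X')=N\ip X{X'}$.

Fix $k\ge3$, and put $\Delta=1/(k+1)$ and $\zeta_\ell=\ell\Delta$. Given admissible kernels $\bK=(K_0,\dots,K_k)$, let $G_0,\dots,G_k$ be independent centered Gaussian fields with these covariances. Define
\[
\Phi_k=\log\int\exp\Big(\sum_{\ell=0}^kG_\ell(X)\Big)\dd X,\qquad\Phi_{\ell-1}=\frac1{\zeta_\ell}\log\E_{G_\ell}e^{\zeta_\ell\Phi_\ell},\qquad\Psi(\bK)=\E\Phi_0 .
\]
Let $\mathcal F_\ell=\sigma(G_0,\dots,G_\ell)$. The \emph{tilted law} $\hP$ of $(G_0,\dots,G_k,X)$ is obtained as follows. The field $G_0$ keeps its law. Given $\mathcal F_{\ell-1}$, the law of $G_\ell$ is tilted by $e^{\zeta_\ell(\Phi_\ell-\Phi_{\ell-1})}$. Finally, $X$ is drawn from the Gibbs measure. The density of $\hP$ is therefore
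\begin{equation}\label{eq:dens}
\exp\Big(\sum_{\ell=0}^kG_\ell(X)-\Delta\sum_{\ell=0}^k\Phi_\ell\Big).
\end{equation}
The derivative of $\Phi_\ell$ in a parameter of the exponent $\sum_jG_j(X)$ is the conditional expectation, under $\hP$ and given $\mathcal F_\ell$, of the derivative of that exponent. We denote by $\hE_\ell$ the expectation over two copies of $\hP$ that share $G_0,\dots,G_\ell$ and are conditionally independent given $\mathcal F_\ell$. The second copy is marked by a prime.

Gaussian integration by parts in~\eqref{eq:dens} gives two standard formulas. The first is
\begin{equation}\label{eq:ibp0}
\hE\,G_0(X)=K_0(X,X)-\Delta\sum_{\ell=0}^k\hE_\ell K_0(X,X').
\end{equation}
For the second, let $\widetilde\bK$ be another admissible tuple and put $A_\ell=\sum_{j\le\ell}(\widetilde K_j-K_j)$. The derivative of $\Psi$ at $\bK$ in the direction $\widetilde\bK-\bK$ is
\begin{equation}\label{eq:deriv}
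\Psi'(\bK)[\widetilde\bK-\bK]=\frac12\Big(A_k(X,X)-\Delta\sum_{\ell=0}^k\hE_\ell A_\ell(X,X')\Big).
\end{equation}

\begin{prop}\label{prop:concave}
The function $\Psi$ is concave on admissible tuples. In particular,
\[
\Psi(\widetilde\bK)\le\Psi(\bK)+\Psi'(\bK)[\widetilde\bK-\bK].
\]
\end{prop}

This is the concavity principle of~\cite{CHI} in our setting. It is proved in Appendix~\ref{app}.

\section{Proofs of the main results}\label{sec:proof}

\subsection{Preliminary remarks}

Since $F_N(\beta)$ is a $\sqrt{\xi(1)/(Nr)}$-Lipschitz function of the disorder, Gaussian concentration reduces Theorem~\ref{thm:main} to the convergence of $\E F_N(\beta)$.

We introduce a finite-$N$ version of the Parisi functional. For $h\in\R^{N\times r}$, let
\[
u_\beta(h)=\frac1\beta\log\int e^{\beta\ip hX}\dd X,\qquad u_\infty(h)=\max_{X\in\St}\ip hX=r\,m_1(\mu_h).
\]
These functions are convex and $\sqrt r$-Lipschitz. Define $T_{c,a}u(h)=c^{-1}\log\E e^{cu(h+\sqrt{Na}Z)}$, with the plain expectation when $c=0$. For $\gamma\in\Gamma_\beta$, let $T_\gamma=T_{\gamma_1,a_1}\cdots T_{\gamma_n,a_n}$ and
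\[
\cP_{N,\beta}(\gamma)=\frac1{Nr}T_\gamma u_\beta(0)-\frac12\int_0^1\gamma\theta' .
\]
The operators $T_{c,a}$ are monotone, commute with the addition of constants, and do not increase Lipschitz constants. Also $T_{c,a}T_{c,a'}=T_{c,a+a'}$, so $T_\gamma$ does not depend on the partition used to describe $\gamma$. If $u$ is $L$-Lipschitz, the Gaussian logarithmic Sobolev inequality gives
\begin{equation}\label{eq:herbst}
0\le\partial_cT_{c,a}u\le NaL^2/2 .
\end{equation}
It follows that
\begin{equation}\label{eq:PLip}
|\cP_{N,\beta}(\gamma)-\cP_{N,\beta}(\tilde\gamma)|\le\xi''(1)\|\gamma-\tilde\gamma\|_{L^1}.
\end{equation}

For $t=(t_0,\dots,t_k)$ with $0\le t_0\le\dots\le t_k\le1$, put $\gamma_t=\Delta\sum_\ell\mathbf 1_{[t_\ell,1)}$. Let $\bK^t$ be the tuple with partial sums $\sum_{j\le\ell}K^t_j=\xi'(t_\ell)\Kl$. We have $T_{1,a}u_1=u_1+aNr/2$ and $\int\gamma_t\theta'=\theta(1)-\Delta\sum_\ell\theta(t_\ell)$. Hence
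\begin{equation}\label{eq:PPsi}
\cP_{N,1}(\gamma_t)=\frac{\Psi(\bK^t)}{Nr}+\frac12\Big(\xi(1)-\xi'(t_k)+\Delta\sum_{\ell=0}^k\theta(t_\ell)\Big).
\end{equation}

\subsection{Proof of the formula at positive temperature}

The proof rests on the next two lemmas, which are established in Subsection~\ref{sub:lemmas}.

\begin{lem}[Synchronization]\label{lem:sync}
Let $K_0=bK_\xi+a_0\Kl$ and $K_\ell=a_\ell\Kl$ for $1\le\ell\le k$. Here $b\in\{0,1\}$, $a_0\ge0$ and $a_1,\dots,a_k>0$ do not depend on $N$. Set
\[
M_\ell=\hE[X\mid\mathcal F_\ell],\qquad q_\ell=\hE\|M_\ell\|^2/r .
\]
Then $0\le q_0\le\dots\le q_k\le1$ and $\hE_\ell\Kl(X,X')=Nrq_\ell$. Moreover, for a constant $C$ depending only on $\xi$,
\[
\limsup_{N\to\infty}\ \Delta\sum_{\ell=0}^k\Big|\frac{\hE_\ell K_\xi(X,X')}{Nr}-\xi(q_\ell)\Big|\le Ck^{-1/8}.
\]
\end{lem}

\begin{lem}[Limit of the linear model]\label{lem:limit}
For $\beta\in(0,\infty]$ and $\gamma\in\Gamma_\beta^+$, we have $\cP_{N,\beta}(\gamma)\to\cP_\beta(\gamma)$.
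\end{lem}

For finite $b$, the set $\Gamma_b$ is totally bounded in $L^1$ and $\Gamma_b^+$ is dense in it. So Lemma~\ref{lem:limit} and~\eqref{eq:PLip} give
\begin{equation}\label{eq:inf}
\lim_{N\to\infty}\inf_{\Gamma_b}\cP_{N,\beta}=\inf_{\Gamma_b^+}\cP_\beta\qquad\text{for every finite }b\le\beta .
\end{equation}
For finite $\beta$ it suffices to treat $\beta=1$, after replacing $\xi$ by $\beta^2\xi$ and $\gamma$ by $\gamma/\beta$. Below, $\mathrm{err}$ denotes any quantity with $\limsup_N|\mathrm{err}|\le Ck^{-1/8}$. We put $\bK^*=(K_\xi,0,\dots,0)$, so that $\Psi(\bK^*)=Nr\,\E F_N(1)$, and
\[
\bK^\circ=(0,k^{-2}\Kl,\dots,k^{-2}\Kl).
\]
By~\eqref{eq:deriv}, adding $\bK^\circ$ to a tuple changes $\Psi$ by at most $Nr/k$.

\begin{proof}[Proof of Theorem~\ref{thm:main} for $\beta=1$ (Upper bound)]
Let $\gamma\in\Gamma_1^+$, and choose $t$ with $\gamma_t=\Delta\lfloor\gamma/\Delta\rfloor$. Apply Proposition~\ref{prop:concave} with $\bK=\bK^t+\bK^\circ$ and $\widetilde\bK=\bK^*$, and let $q_\ell$ be the overlaps of $\bK$. By Lemma~\ref{lem:sync},
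\[
\E F_N(1)\le\frac{\Psi(\bK^t)}{Nr}+\frac12\Big(\xi(1)-\xi'(t_k)+\Delta\sum_\ell\big[\xi'(t_\ell)q_\ell-\xi(q_\ell)\big]\Big)+\mathrm{err}.
\]
Since $\xi$ is convex on $[0,1]$, the term in square brackets is at most $\theta(t_\ell)$. By~\eqref{eq:PPsi} and~\eqref{eq:PLip}, we obtain $\E F_N(1)\le\cP_{N,1}(\gamma)+\mathrm{err}$. Let $N\to\infty$ and then $k\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} for $\beta=1$ (Lower bound)]
Now let $q=(q_\ell)$ be the overlaps of $\bK=\bK^*+\bK^\circ$. Apply Proposition~\ref{prop:concave} with $\widetilde\bK=\bK^q$. By Lemma~\ref{lem:sync},
\[
\frac{\Psi(\bK^q)}{Nr}\le\E F_N(1)+\frac12\Big(\xi'(q_k)-\xi(1)-\Delta\sum_\ell\theta(q_\ell)\Big)+\mathrm{err}.
\]
By~\eqref{eq:PPsi}, this says that
\begin{equation}\label{eq:lower}
\E F_N(1)\ge\cP_{N,1}(\gamma_q)+\mathrm{err}.
\end{equation}
We conclude from~\eqref{eq:inf}, letting $N\to\infty$ and then $k\to\infty$.
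\end{proof}

\subsection{Proof of the formula for the ground state}

We use the standard net estimate $\E\sup_{\|x\|\le1}\|\nabla H_N(x)\|\le CN$. In particular, $\E F_N(\infty)\le C$.

We first bound the order parameter found in~\eqref{eq:lower}. In that construction $G_0=\cH$ keeps its law under $\hP$. Since $\xi(q)\le q\xi(1)$ on $[0,1]$, formula~\eqref{eq:ibp0} and Lemma~\ref{lem:sync} give
\[
\xi(1)\int_0^1\gamma_q=\xi(1)\Delta\sum_\ell(1-q_\ell)\le\xi(1)-\Delta\sum_\ell\xi(q_\ell)\le\E F_N(\infty)+\mathrm{err}.
\]
Apply this and~\eqref{eq:lower} to $\beta^2\xi$, rescale, and take $k$ large. We obtain a constant $C_0$, depending only on $\xi$, with the following property. For all $\beta<\infty$, all $\varepsilon>0$ and all large $N$, there is $\gamma^N\in\Gamma_\beta$ such that
\begin{equation}\label{eq:gammaN}
\E F_N(\beta)\ge\cP_{N,\beta}(\gamma^N)-\varepsilon,\qquad\int_0^1\gamma^N\le C_0 .
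\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main} for $\beta=\infty$]
Let $\varepsilon\in(0,1)$ and $\beta<\infty$, and put $\delta=\beta^{-1}\log(3/\varepsilon)$. The set $\St$ is covered by at most $(3/\varepsilon)^{Nr}$ balls of radius $\varepsilon\sqrt r$ centered in $\St$. All such balls have the same measure, which is therefore at least $(\varepsilon/3)^{Nr}$. Integrating over the ball around a maximizer gives
\begin{equation}\label{eq:ball}
0\le\E F_N(\infty)-\E F_N(\beta)\le C\varepsilon+\delta,\qquad u_\infty-\varepsilon\sqrt r\,\|\cdot\|-Nr\delta\le u_\beta\le u_\infty .
\end{equation}

If $\gamma\in\Gamma_\infty^+$ and $\beta\ge\sup\gamma$, then~\eqref{eq:ball} and the formula at finite $\beta$ give
\[
\limsup\E F_N(\infty)\le\cP_\infty(\gamma)+C\varepsilon+\delta .
\]
Letting $\beta\to\infty$ and then $\varepsilon\to0$ proves the upper bound.

For the lower bound, let $v(s)=(Nr)^{-1}T_{\gamma^N}(u_\infty+s\sqrt r\|\cdot\|)(0)$. This function is convex by H\"older's inequality, and $v(0)\ge0$. By~\eqref{eq:herbst} and~\eqref{eq:gammaN}, $v(1)\le2\sqrt{\xi'(1)}+2\xi''(1)C_0$. Hence $v(0)-v(-\varepsilon)\le\varepsilon(v(1)-v(0))\le C\varepsilon$, where $C$ does not depend on $\beta$. Together with~\eqref{eq:gammaN} and~\eqref{eq:ball}, this yields
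\[
\E F_N(\infty)\ge\cP_{N,\infty}(\gamma^N)-C\varepsilon-\delta .
\]
Since $\gamma^N\in\Gamma_\beta$, \eqref{eq:inf} gives $\liminf\E F_N(\infty)\ge\inf_{\Gamma_\infty^+}\cP_\infty-C\varepsilon-\delta$. Again let $\beta\to\infty$ and then $\varepsilon\to0$.
\end{proof}

\subsection{Proofs of the intermediate results}\label{sub:lemmas}

\begin{proof}[Proof of Lemma~\ref{lem:sync}]
The first two assertions hold because $(M_\ell)$ is a martingale with $\|M_\ell\|^2\le r$. For $1\le m\le k$, realize $G_m(X)=\sqrt{Na_m}\ip{Z_m}X$, and define the $r\times r$ matrices
\[
B_m=\frac{X^\top Z_m}{\sqrt{Na_m}},\qquad\bar Q_\ell=\hE M_\ell^\top M_\ell=\hE X^\top M_\ell=\hE_\ell X^\top X' .
\]
All $o(\cdot)$ terms are for fixed $k$ and $a_0,\dots,a_k$.

\emph{Step 1: concentration along signed permutations.}
Let $\|B\|_\diamond=\max_\Pi\ip B\Pi$, where $\Pi$ ranges over the signed permutation matrices. There are at most $(2r)^r$ of them. We claim that
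\begin{equation}\label{eq:conc}
\hE\|B_m-\hE B_m\|_\diamond=o(r).
\end{equation}
Fix $\Pi$ and let $y=Na_m\ip{B_m}\Pi=\sqrt{Na_m}\ip{Z_m}{X\Pi}$. For $t\in\R$, replace $G_m$ by $G_m+ty$, and denote the resulting quantities by $\Phi_\ell(t)$ and $\Psi(t)$. The new kernel at level $m$ is
\[
Na_m\ip{X(I_r+t\Pi)}{X'(I_r+t\Pi)}.
\]
It is admissible and quadratic in $t$, and the coefficient of $t^2$ is bounded by $Nra_m$. Proposition~\ref{prop:concave} gives $\Psi(t)\le\Psi(0)+ct+Nra_mt^2$ for all $t$ and some constant $c$. Necessarily $c=\Psi'(0)=\hE y$.

Put $d_\ell=\Phi_\ell(t)-\Phi_\ell(0)$. By the definition of $\hP$,
\[
e^{d_k}=\hE[e^{ty}\mid\mathcal F_k],\qquad e^{\zeta_\ell d_{\ell-1}}=\hE[e^{\zeta_\ell d_\ell}\mid\mathcal F_{\ell-1}].
\]
For $0<s\le\zeta_1$, repeated use of Jensen's inequality gives $\hE e^{sty}\le\E e^{sd_0}$. The variable $d_0$ has mean $\Psi(t)-\Psi(0)$. It is a $2\sqrt{K_0(X,X)}$-Lipschitz function of the standard Gaussian vector that generates $G_0$. Therefore
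\[
\log\hE e^{st(y-\hE y)}\le C'Nr(st^2+s^2),
\]
where $C'$ does not depend on $N$ or $\Pi$. Summing over $\Pi$ and using Jensen's inequality, we get, for $t>0$,
\[
Na_m\,\hE\|B_m-\hE B_m\|_\diamond\le\frac{r\log(2r)+C'Nr(st^2+s^2)}{st}.
\]
With $s=t^2=(\log(2r)/N)^{1/2}$, the right side is $O(Nr\sqrt s)$. This proves~\eqref{eq:conc}.

\emph{Step 2: the test matrix.}
Fix $2\le\ell\le k-1$ and work under $\hE_\ell$. Let
\[
R=X^\top X'-\bar Q_\ell,\qquad f=(R_{ij}^3)_{i,j},\qquad S_\ell=\frac1r\hE_\ell\ip fR=\frac1r\hE_\ell\sum_{i,j}R_{ij}^4 .
\]
Since $\|R\|_{\mathrm{op}}\le2$, every row and column of $R$ has Euclidean norm at most $2$. Hence $\|f\|\le8\sqrt r$, and the matrix $(|f_{ij}|/8)$ is doubly substochastic. It is then dominated entrywise by a doubly stochastic matrix, so Birkhoff's theorem gives $|\ip fB|\le8\|B\|_\diamond$ for every $B$. Thus~\eqref{eq:conc} implies
\begin{equation}\label{eq:test}
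\hE_\ell\ip f{B_m}=\hE_\ell\ip f{\hE B_m}+o(r).
\end{equation}

\emph{Step 3: two identities.}
We have $\nabla_{Z_m}\Phi_j=\sqrt{Na_m}M_j$ for $j\ge m$. Integration by parts in~\eqref{eq:dens} gives $\hE B_m=I_r-\Delta\sum_{j\ge m}\bar Q_j$, and so
\begin{equation}\label{eq:mean}
\hE B_{m+1}-\hE B_m=\Delta\bar Q_m .
\end{equation}
The logarithm of the density of the two copies is
\[
\sum_{j=0}^k\big(G_j(X)+G_j'(X')\big)-\Delta\sum_{j>\ell}(\Phi_j+\Phi_j')-(\zeta_{\ell+1}+\Delta)\Phi_\ell-\Delta\sum_{j<\ell}\Phi_j,
\]
where $G_j'=G_j$ for $j\le\ell$. The matrix $f$ is a function of $(X,X')$ alone. Integration by parts in $Z_m$ therefore gives $\hE_\ell\ip f{B_m}=\hE_\ell\ip f{X^\top V_m}$, where
\begin{align*}
V_{\ell+1}&=X-\Delta\sum_{j>\ell}M_j,\\
V_\ell&=V_{\ell+1}+X'-\Delta\sum_{j>\ell}M_j'-(\zeta_{\ell+1}+\Delta)M_\ell,\\
V_{\ell-1}&=V_\ell-\Delta M_{\ell-1}.
\end{align*}
Subtract the identities for $m=\ell$ and $m=\ell-1$, and use~\eqref{eq:test} and~\eqref{eq:mean}. This gives
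\begin{equation}\label{eq:id1}
\hE_\ell\ip f{X^\top M_{\ell-1}-\bar Q_{\ell-1}}=o(r).
\end{equation}
Next subtract the identities for $m=\ell$ and $m=\ell+1$. For $j\ge\ell$, put $R_j=X^\top M_j'-\bar Q_\ell$, where $M'_\ell=M_\ell$. Since $\Delta(k-\ell)=1-\zeta_{\ell+1}$, the terms in $\bar Q_\ell$ cancel and we find
\begin{equation}\label{eq:id2}
\hE_\ell\ip fR=\Delta\sum_{j>\ell}\hE_\ell\ip f{R_j}+(\zeta_{\ell+1}+\Delta)\,\hE_\ell\ip f{R_\ell}+o(r).
\end{equation}

\emph{Step 4: the fourth moment.}
By conditional independence of the copies, $R_j=\hE_\ell[R\mid X,\mathcal F_j']$. The inequalities of H\"older and Jensen then give $\hE_\ell\ip f{R_j}\le rS_\ell$. Inserting this in~\eqref{eq:id2} for $j>\ell$, we obtain
\[
\zeta_{\ell+1}\,rS_\ell\le(\zeta_{\ell+1}+\Delta)\,\hE_\ell\ip f{R_\ell}+o(r).
\]
Let $\Lambda=X^\top(M_\ell-M_{\ell-1})$. Then $\hE\Lambda=\bar Q_\ell-\bar Q_{\ell-1}$ and $\hE\|\Lambda\|^2\le r(q_\ell-q_{\ell-1})$. By~\eqref{eq:id1} and the Cauchy--Schwarz inequality,
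\[
\hE_\ell\ip f{R_\ell}=\hE_\ell\ip f{\Lambda-\hE\Lambda}+o(r)\le8r\sqrt{q_\ell-q_{\ell-1}}+o(r).
\]
As $\Delta\le\zeta_{\ell+1}$, it follows that $S_\ell\le16\sqrt{q_\ell-q_{\ell-1}}+o(1)$. For $\ell\in\{0,1,k\}$ we define $S_\ell$ in the same way and use the trivial bound $S_\ell\le16$. Since $\sum_\ell(q_\ell-q_{\ell-1})\le1$,
\begin{equation}\label{eq:S}
\Delta\sum_{\ell=0}^kS_\ell\le Ck^{-1/2}+o(1).
\end{equation}

\emph{Step 5: conclusion.}
The model is invariant under permutations of the columns. So the diagonal entries of $\bar Q_\ell$ equal $q_\ell$, and its off-diagonal entries are all equal. As $\|\bar Q_\ell\|_{\mathrm{op}}\le1$, the latter are at most $(r-1)^{-1/2}$ in absolute value. On $[-1,1]$ the function $\xi$ is Lipschitz and $|\xi(x)|\le C|x|^3$. Hence
\[
\Big|\sum_{i,j}\xi(Q_{ij})-r\xi(q_\ell)\Big|\le C\sum_i|R_{ii}|+C\sum_{i,j}|R_{ij}|^3+o(r).
\]
By H\"older's inequality and $\|R\|^2\le4r$, the expectation of the right side is at most $CrS_\ell^{1/4}+o(r)$. Average over $\ell$ and apply~\eqref{eq:S}.
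\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:limit}]
The function $u_\beta$ is invariant under left and right rotations, and it is $1$-Lipschitz for the nuclear norm. Each $T_{c,a}$ preserves both properties. For a function $u$ with these properties, we can write $u(NB)=Nr\,\phi_N(\mu_B)$ with $\phi_N$ $1$-Lipschitz for $W_1$. We extend $\phi_N$ to a $1$-Lipschitz function on $\cM_1$.

Say that $u$ has limit $\phi$ if $\phi_N(\mu_{B_N})\to\phi(\mu)$ whenever $B_N$ is bounded in operator norm and $\mu_{B_N}\to\mu$. In that case $\phi_N$ converges uniformly on compact subsets of $\cM_1$ to the continuous extension of $\phi$. By Lemma~\ref{lem:GH}, $u_\beta$ has limit $g_\beta$.

Suppose that $u$ has limit $\phi$. Let $c,a>0$, let $B_N$ be as above, and put $\widetilde Z=\sqrt{a/N}\,Z$. Shift the Gaussian measure by $B_N$, then average over the singular vectors of $\widetilde Z$. This gives
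\[
e^{cT_{c,a}u(NB_N)}=\E\exp\Big(Nr\Big[c\,\phi_N(\mu_{\widetilde Z})+J_N(B_N/a,\widetilde Z)-\frac{m_2(\mu_{B_N})}{2a}\Big]\Big).
\]
By~\eqref{eq:JLip} and Lemma~\ref{lem:GH}, the bracket is a uniformly Lipschitz function of $\mu_{\widetilde Z}$ that converges uniformly on compact sets. It grows at most linearly in $m_1$, so the moment condition in Varadhan's lemma holds. By Lemma~\ref{lem:HP}, $T_{c,a}u$ has limit
\[
\mu\mapsto\sup_\nu\{\phi(\nu)-D_a(\mu,\nu)/c\}.
\]
The supremum may be restricted to $\cM$, because conditioning $\nu$ on $[0,L]$ and letting $L\to\infty$ approximates it in $W_1$ and in the value of $I$. Apply this $n$ times and evaluate at $B=0$.
\end{proof}

\section{Analysis of the variational formula}\label{sec:analysis}

We begin by interpreting $\psi$. The likelihood ratio of $B=\sqrt s\,U+Z/\sqrt N$ with respect to $Z/\sqrt N$ is
\[
L_s(B)=\exp\big(Nr[J_N(\sqrt s\,U_0,B)-s/2]\big),
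\]
where $U_0$ is any fixed frame. Let $\psi_N(s)=(Nr)^{-1}\E\log L_s(B)$ be the normalized relative entropy.

\begin{lem}\label{lem:psi}
We have $\psi_N(s)\to\psi(s)$ for all $s\ge0$, and $\psi(s)\le Cs^2$.
\end{lem}

\begin{proof}
Tilt the principle of Lemma~\ref{lem:HP} by $L_s$. Then $\mu_B$ satisfies a large deviation principle with rate function $I-J(\delta_{\sqrt s},\cdot)+s/2$. Since $\mu_B\to\rho_s$ in probability, this function vanishes at $\rho_s$. Hence $\psi_N(s)\to J(\delta_{\sqrt s},\rho_s)-s/2=I(\rho_s)$.

By Jensen's inequality, $Nr\psi_N(s)\le\log\E e^{sN\ip U{U_0}}$. This is at most $Cs^2Nr$ by concentration of measure on the orthogonal group.
\end{proof}

\begin{lem}\label{lem:RS}
We have $\lim\E F_N(1)=\xi(1)/2$ if and only if $2\psi(\xi'(q))\le\theta(q)$ for all $q\in[0,1]$.
\end{lem}

\begin{proof}
Jensen's inequality gives $\E F_N(1)\le\xi(1)/2$. Put $h_N(q)=\theta(q)/2-\psi_N(\xi'(q))$.

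Suppose that the condition holds. Let $y_t=tU+b_t$ for $0\le t\le\bar t=N\xi'(1)$, where $b$ is a standard Brownian motion in $\R^{N\times r}$. The posterior mean $M_t=\nabla u_1(y_t)$ is a martingale, and $w_t=y_t-\int_0^tM$ is a Brownian motion in the filtration of $y$. It\^o's formula gives
\begin{equation}\label{eq:ito}
Nr\psi_N(t/N)=\E u_1(y_t)-\frac{tr}2=\frac12\int_0^t\E\|M\|^2 .
\end{equation}
In particular $0\le\psi_N'\le1/2$, so $\psi_N\to\psi$ locally uniformly and $\min_{[0,1]}h_N\ge-o(1)$.

Let $\gamma\in\Gamma_1$, and define $\tilde\gamma$ by $\tilde\gamma(N\xi'(q))=\gamma(q)$. The number $T_\gamma u_1(0)$ is the value at $(0,0)$ of the solution of
\[
\partial_t\Phi+\tfrac12(\Tr\nabla^2\Phi+\tilde\gamma\|\nabla\Phi\|^2)=0,\qquad\Phi(\bar t,\cdot)=u_1 .
\]
As in~\cite{AC15}, It\^o's formula along $w_t+\int_0^t\tilde\gamma M$ gives
\[
T_\gamma u_1(0)\ge\E u_1\Big(y_{\bar t}-\int_0^{\bar t}(1-\tilde\gamma)M\Big)-\frac12\int_0^{\bar t}\tilde\gamma\,\E\|M\|^2 .
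\]
Bound the convex function $u_1$ below by its tangent at $y_{\bar t}$. Using $\E\ip{M_{\bar t}}{M_t}=\E\|M_t\|^2$ and~\eqref{eq:ito}, we find that the right side is at least
\[
\frac{\bar tr}2-\frac12\int_0^{\bar t}(1-\tilde\gamma)\,\E\|M\|^2 .
\]
Therefore
\[
\cP_{N,1}(\gamma)\ge\frac{\xi(1)}2+\int_0^1(1-\gamma)h_N'\ge\frac{\xi(1)}2+\min_{[0,1]}h_N .
\]
The last step holds because $\gamma$ is nondecreasing and $h_N(0)=0$, so that the integral is an average of values of $h_N$. Theorem~\ref{thm:main} now gives $\lim\E F_N(1)=\xi(1)/2$.

Conversely, suppose that the condition fails at $q$, and let $s=\xi'(q)$. Take $\gamma=1-\varepsilon\mathbf 1_{[0,q)}$ with $0<\varepsilon\le1/2$. The definitions give
\[
\cP_{N,1}(\gamma)=\frac{\xi(1)}2+\frac{\varepsilon\theta(q)}2+\frac{\log\E L_s(B)^{-\varepsilon}}{(1-\varepsilon)Nr}.
\]
Given $U$, the variable $\log L_s(B)$ is a $\sqrt{Nrs}$-Lipschitz function of $Z$, and its law does not depend on $U$. Gaussian concentration gives $\cP_{N,1}(\gamma)\le\xi(1)/2+\varepsilon h_N(q)+\varepsilon^2s$. For small $\varepsilon$, the limit of the right side is below $\xi(1)/2$, and Theorem~\ref{thm:main} finishes the proof.
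\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:threshold}]
We have $\psi(s)\le\min(Cs^2,s/2)$, and $\psi(s)>0$ for $s>0$ because $\rho_s\ne\rho_0$. Hence $\lc\in(0,\infty)$. For the mixture $\beta^2q^p$, the condition of Lemma~\ref{lem:RS} reads
\[
2\psi(p\beta^2q^{p-1})\le(p-1)\beta^2q^p\qquad\text{for }q\in[0,1].
\]
If it holds at $q=1$, then it holds for all $q>1$, because $\psi$ is $\frac12$-Lipschitz. With $s=p\beta^2q^{p-1}$, the condition is thus equivalent to
\begin{equation}\label{eq:leg}
2\psi(s)\le\sup_{t\ge0}(st-\beta^2t^p)\qquad\text{for all }s\ge0 .
\end{equation}
Solving for $\beta$ gives $\beta\le\lc$. This proves the assertion on $F_N(\beta)$.

Let $P_\lambda$ be the law of $Y$, and let $L=\mathrm dP_\lambda/\mathrm dP_0=\int e^{\lambda\cL(X)-\lambda^2Nr/2}\dd X$. The two normalized relative entropies are
\[
\kappa_+(\lambda)=\frac{\E_{P_\lambda}\log L}{Nr},\qquad\kappa_-(\lambda)=-\frac{\E_{P_0}\log L}{Nr}=\lambda\Big(\frac\lambda2-\E F_N(\lambda)\Big).
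\]
The function $\log L$ is rotation invariant and $\lambda\sqrt{Nr}$-Lipschitz in $Y$. It is therefore sub-Gaussian with variance proxy $\lambda^2Nr$ under both $P_0$ and $P_\lambda$. The entropy inequality, applied under each of them, gives
\[
\kappa_++\kappa_-\le\lambda\sqrt{2\min(\kappa_+,\kappa_-)}.
\]
Consequently, $\kappa_+(\lambda)\to0$ if $\lambda\le\lc$, and $\liminf\kappa_+(\lambda)>0$ if $\lambda>\lc$.

Let $c(\lambda)=r^{-1}\E\|\E[\tau(U)\mid Y]\|^2$. This function is nondecreasing, and $\mathrm d\kappa_+/\mathrm d(\lambda^2)=c/2$ by the I-MMSE relation~\cite{GSV}. For $\lambda<\lc$, we get
\[
(\lc^2-\lambda^2)\,c(\lambda)\le2\kappa_+(\lc)\to0 .
\]
Every estimator satisfies $|\E\corr(X)|\le\sqrt{c(\lambda)}$, so (1) follows. A posterior sample satisfies $\E\corr(X)=c(\lambda)\ge2\kappa_+(\lambda)/\lambda^2$, which gives (2).

Finally, $\max\cL$ is rotation invariant and $\sqrt{Nr}$-Lipschitz in $Y$, so it concentrates under $P_\lambda$. By the entropy inequality, its means under $P_\lambda$ and $P_0$ differ by at most $Nr\sqrt{2\kappa_+}$. The first part of (3) now follows from Theorem~\ref{thm:main}. For the second part, the maximizer $X$ satisfies
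\[
\lambda Nr\corr(X)+\max\cH\ge\cL(X)\ge\cL(U)=\lambda Nr+\cH(U),
\]
and $\cH(U)$ has variance $Nr$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:strict}]
If $v=m_2(\nu)\in(0,\infty)$, the definition of $I$ gives
\begin{equation}\label{eq:scale}
I(\nu)=\tfrac12(v-1-\log v)+I(v^{-1/2}\cdot\nu).
\end{equation}
Expanding~\eqref{eq:DS} at infinity gives $m_2(\rho_s)=1+s$ and $m_4(\rho_s)=(1+s)^2+\alpha(1+2s)$. For $s>0$, the fourth moments show that $(1+s)^{-1/2}\cdot\rho_s\ne\rho_0$. Hence
\[
2\psi(s)>2\psi_0(s):=s-\log(1+s)=\sup_{0\le t<1}\big(st+t+\log(1-t)\big).
\]
By Legendre duality in~\eqref{eq:leg}, the constant $\lc(p,0)$ is given by~\eqref{eq:lc} with $\psi_0$ in place of $\psi$. That infimum is attained, since the ratio diverges at $0$ and at $\infty$. The first inequality follows.

For the second, take the constant order parameter $\gamma=z/\sqrt{p(1+z)}$. Theorem~\ref{thm:main} gives
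\[
E_p(\alpha)\le\sup_{\nu\in\cM_1}\{\sqrt p\,m_1(\nu)-I(\nu)/\gamma\}-\gamma(p-1)/2 .
\]
The supremum is attained, because $I$ is a good rate function and~\eqref{eq:scale} holds. The maximizer is not a Dirac mass, since $I$ is infinite on these, so it satisfies $m_1<\sqrt{m_2}$. By~\eqref{eq:scale},
\[
E_p(\alpha)<\sup_{v>0}\Big\{\sqrt{pv}-\frac{v-1-\log v}{2\gamma}\Big\}-\frac{\gamma(p-1)}2 .
\]
The last supremum is attained at $v=1+z$. The equation for $z$ is equivalent to $z-\log(1+z)=\gamma^2(p-1)$. The right side therefore equals $\sqrt{p(1+z)}-\gamma(p-1)=E_p(0)$.
\end{proof}

\appendix
\section{Auxiliary results for Section~\ref{sec:back}}\label{app}

We prove Proposition~\ref{prop:concave}. To pass from finite sets to $\St$, we replace transitivity by a minimization over external potentials; a similar optimization defines the initial condition in~\cite{CHI}. For $x\in\R^n$, put
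\[
\lse(x)=\log\sum_ie^{x_i},\qquad w=\nabla\lse(x),\qquad\Sigma=\nabla^2\lse(x)=\diag(w)-ww^\top .
\]

\begin{lem}\label{lem:bochner}
If $x$ is a log-concave random vector and $A$ is a symmetric matrix, then
\[
\min_{b\in\R^n}\E\,(Aw-b)^\top\Sigma(Aw-b)\le\tfrac12\,\E\Tr(A\Sigma A\Sigma).
\]
\end{lem}

\begin{proof}
The integrands are bounded and continuous, and $\E\Sigma$ is positive definite on the orthogonal complement of the constant vectors. Both sides are therefore continuous under weak convergence of the law of $x$. We may thus assume that $x$ has a smooth positive log-concave density $\varrho$ on a closed ball.

Let $b$ be a minimizer, and let $f_i=(Aw-b)_i-w^\top(Aw-b)$. Then $\sum_iw_if_i=0$ and $\E w_if_i=0$ for each $i$. The left side of the lemma equals $\mathcal V:=\E\sum_iw_if_i^2$.

Minimize
\[
\E\Big[\frac12\sum_{i,j}\Sigma_{ij}\nabla\phi_i\cdot\nabla\phi_j-\sum_iw_if_i\phi_i\Big]
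\]
over $H^1$ functions $\phi_1,\dots,\phi_{n-1}$ on the ball, with $\phi_n=0$. The matrix $(\Sigma_{ij})_{i,j<n}$ is uniformly positive definite there, and $\E w_if_i=0$. So a minimizer exists, and it is smooth up to the boundary by elliptic regularity. Set $v_i=\nabla\phi_i-\sum_jw_j\nabla\phi_j$, so that $\sum_iw_iv_i=0$. The Euler--Lagrange equations say that $v_i$ is tangent to the boundary and that
\[
-\operatorname{div}(\varrho w_iv_i)=\varrho w_if_i .
\]
They hold for $i<n$, and hence for $i=n$ by summation.

The Hessian of $-\log(\varrho w_i)$ is at least $\Sigma$. Apply the integrated Bochner identity to the tangent field $v_i$ and the density $\varrho w_i$. The boundary term is nonnegative because the ball is convex. Summing over $i$, we obtain
\begin{equation}\label{eq:boch}
\mathcal V\ge\E\sum_iw_i\big[\Tr((\nabla v_i)^2)+v_i^\top\Sigma v_i\big].
\end{equation}
Let $\omega_{ij}=v_i\cdot(e_j-w)$ and $D=\sum_iw_i\nabla v_i$. Each $\nabla v_i-D$ is a combination of Hessians, and so it is symmetric. Hence $\sum_iw_i\Tr((\nabla v_i)^2)\ge\Tr(D^2)$. Differentiating $\sum_iw_iv_i=0$ gives $D=-\sum_iw_iv_i(e_i-w)^\top$, so that
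\[
\Tr(D^2)=\sum_{i,j}w_iw_j\omega_{ij}\omega_{ji}.
\]
Also $v_i^\top\Sigma v_i=\sum_jw_j\omega_{ij}^2$. With $\bar\omega=(\omega+\omega^\top)/2$, inequality~\eqref{eq:boch} becomes
\[
\mathcal V\ge2\,\E\sum_{i,j}w_iw_j\bar\omega_{ij}^2 .
\]

On the other hand, the two centering properties of $f$ and an integration by parts give
\[
\mathcal V=\E\sum_iw_if_i(Aw)_i=\E\sum_iw_iv_i\cdot\nabla(Aw)_i=\E\sum_{i,j}w_iw_j\omega_{ij}A_{ij}.
\]
The matrix $\omega$ has zero $w$-average in each index. We may therefore replace $A_{ij}$ by the symmetric matrix $\hat A_{ij}=(e_i-w)^\top A(e_j-w)$, and then $\omega$ by $\bar\omega$. Since $\sum_{i,j}w_iw_j\hat A_{ij}^2=\Tr(A\Sigma A\Sigma)$, the Cauchy--Schwarz inequality gives $\mathcal V^2\le(\mathcal V/2)\,\E\Tr(A\Sigma A\Sigma)$.
\end{proof}

\begin{lem}\label{lem:finite}
Let $y$ be a log-concave random vector in $\R^n$, and let $\nu$ be a probability vector with positive entries. Let $g_C$ be a centered Gaussian vector with covariance $C$, independent of $y$. Then
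\[
\mathcal W(C)=\min_{V\in\R^n}\{\E\lse(y+g_C+V)-\nu\cdot V\}
\]
is a concave function of $C$.
\end{lem}

\begin{proof}
The minimum exists because its argument is coercive modulo constant vectors, and $\mathcal W$ is continuous. Consider a segment $C_s=C_0+sA$ of covariance matrices, an interior point $s_0$, and a minimizer $V$ at $s_0$. The vector $x=y+g_{C_{s_0}}+V$ is log-concave. Take $b$ from Lemma~\ref{lem:bochner} and let $v_i=b_i-A_{ii}/2$. The function
\[
\chi(s)=\E\lse\big(y+g_{C_s}+V+(s-s_0)v\big)-\nu\cdot\big(V+(s-s_0)v\big)
\]
lies above $\mathcal W(C_s)$ and touches it at $s_0$. Let $\mathcal D=\frac12\sum_{i,j}A_{ij}\partial_i\partial_j+v\cdot\nabla$. Then $\mathcal D\lse=b\cdot w-\frac12w^\top Aw$, and $\mathcal Dw=\nabla\mathcal D\lse=\Sigma(b-Aw)$. Consequently,
\[
\chi''(s_0)=\E\,\mathcal D^2\lse(x)=\E\Big[(b-Aw)^\top\Sigma(b-Aw)-\tfrac12\Tr(A\Sigma A\Sigma)\Big]\le0 .
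\]
A continuous function that is touched from above in this way at every interior point is concave.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:concave}]
We use the Ruelle cascade with parameters $\zeta_1<\dots<\zeta_k$. The children of each vertex at depth $\ell-1$ carry the points of an independent Poisson process of intensity $\zeta_\ell t^{-1-\zeta_\ell}\mathrm dt$. For a leaf $a$, let $e^{y_a}$ be the product of the points along its path. Attach an independent copy of $G_\ell$ to each vertex at depth $\ell$, and let $G(a,X)$ be the sum of the fields along the path to $a$. By~\cite[Theorem 2.9]{Pan},
\begin{equation}\label{eq:rpc}
\Psi(\bK)=\E\log\sum_ae^{y_a}\int e^{G(a,X)}\dd X-\E\log\sum_ae^{y_a}.
\end{equation}
The last term does not depend on $\bK$. It is finite because the total mass is a multiple of a positive stable variable.

At each vertex, keep only the $n$ largest points and label them in uniformly random order. These points have the form $e^{-\eta_j/\zeta_\ell}$, where $(\eta_1,\dots,\eta_n)$ has density proportional to $\exp(\sum_j\eta_j-e^{\max_j\eta_j})$. This density is log-concave and symmetric. Hence $(y_a)_{a\in\{1,\dots,n\}^k}$ is log-concave, and its law is invariant under the automorphisms of the truncated tree. Let $\Psi_n(\bK)$ be the first term of~\eqref{eq:rpc} for this tree. By monotone convergence, it suffices to show that $\Psi_n$ is concave.

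Let $\nu$ be the product of the uniform law on the leaves and $\mathrm dX$. The averaged Gibbs measure is invariant under tree automorphisms and under $O(N)$, so it equals $\nu$. By Jensen's inequality, every bounded function $V$ satisfies
\begin{equation}\label{eq:V}
\E\log\sum_a\int e^{y_a+G(a,X)+V(a,X)}\dd X-\int V\dd\nu\ge\Psi_n(\bK),
\end{equation}
with equality for $V=0$.

Partition $\St$ into finitely many cells of positive measure and diameter at most $\delta$. Let $G^\delta$ be obtained by evaluating $G$ at one fixed point of each cell. Replace $G$ by $G^\delta$ in the left side of~\eqref{eq:V}, and minimize over functions $V(a,\cdot)$ that are constant on cells. The covariance of $G^\delta$ is linear in $\bK$, so the result is concave in $\bK$ by Lemma~\ref{lem:finite}. By~\eqref{eq:V}, it differs from $\Psi_n(\bK)$ by at most $\E\sup|G-G^\delta|$, which tends to zero with $\delta$. Hence $\Psi_n$ is concave.
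\end{proof}

\end{document}
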